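\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Lev}{\operatorname{Lev}}
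\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Algebraicity of hyperk\"ahler cone metrics on symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every symplectic singularity carries a canonical hyperk\"ahler cone metric, obtained by solving a degenerate Monge--Amp\`ere equation. In this paper we show that this metric is always algebraic. We first identify the orbits of the quaternionic Euler vector fields with isolated solutions of a system of polynomial equations. From this we deduce that the hyperk\"ahler potential is an algebraic function of the coordinates and their conjugates. As applications, the potential is H\"older continuous across the singular locus, the cone is the metric completion of its smooth part, and hyperk\"ahler rotation acts on the whole cone by semialgebraic homeomorphisms. The singularities need not be isolated.
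\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{History}

A hyperk\"ahler cone is governed by one function, the square $r^2$ of the distance to the vertex, which is a K\"ahler potential for all the complex structures at once (\cite{Swann}). The best understood examples are the finite dimensional hyperk\"ahler quotients of flat space (\cite{HKLR}), where $r^2$ is algebraic by construction. Kronheimer \cite{Kronheimer} found cone metrics on all complex nilpotent orbits by gauge theory, and here the potential is much less accessible. Kobak and Swann \cite{KS1,KS2} and Villumsen \cite{Villumsen} obtained formulas for it on certain orbits, either by returning to finite dimensional quotients or by exploiting small cohomogeneity.

It is now known that these examples belong to a general phenomenon. Kaledin \cite{Kaledin} predicted that every symplectic singularity in the sense of Beauville \cite{Beauville} is conical. Namikawa and Odaka \cite{NO} related this prediction to Calabi--Yau cone metrics and established it under global hypotheses, and Xu and Zhuang \cite{XZ} proved it in general. Odaka \cite{Odaka} then showed that every symplectic singularity is the vertex of an affine variety $X$ whose smooth part is a hyperk\"ahler cone. This applies, for instance, to all singularities of Coulomb branches (\cite{Bellamy}), for which no quotient description is available in general.

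The metric in Odaka's theorem comes from an existence theorem for a degenerate complex Monge--Amp\`ere equation. That theorem provides a potential which is smooth on the regular locus and locally bounded near the singular locus, but no formula for it. Two questions arise.

\begin{question}\label{q:main}
Let $r$ be the radius function of the hyperk\"ahler cone $X$ of a symplectic singularity.
\begin{enumerate}
\item Is $r^2$ an algebraic function of the coordinates of $X$ and their complex conjugates?
\item Does $r$ extend continuously across the singular locus?
\end{enumerate}
\end{question}

The first question is suggested by the computations just mentioned; we have not seen it stated in this generality. The second is raised for Calabi--Yau cones by Nghiem \cite[\S\,3.6]{Nghiem} and is left open in \cite[\S\,2.1]{Odaka}. On projective varieties, continuity of singular K\"ahler--Einstein potentials is studied in \cite{GGZ,ChoChoi}, and the comparison between a singular K\"ahler--Einstein variety and its metric completion is studied in \cite{DS,Sz}. Those analytic methods have a much wider scope than ours, but they say nothing about algebraicity.

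\subsection{Summary of method}

We answer both parts of Question \ref{q:main} affirmatively. The properties of Odaka's cones that we use are collected in Definition \ref{defn:cone}, under the name \emph{affine hyperk\"ahler cone}. We write $U$ for the smooth locus of such a cone $X$ with the vertex removed. Recall that a \emph{Nash} function is one that is smooth and semialgebraic. Such a function satisfies a nontrivial polynomial equation whose coefficients are polynomials in the real coordinates. Our main result is the following (see Theorem \ref{thm:nash}).

\begin{theorem}\label{thm:main1}
The potential $r^2$ of an affine hyperk\"ahler cone is a Nash function on $U$. The metric and the three complex structures are Nash tensor fields. In particular, this holds for the hyperk\"ahler cone of every symplectic singularity.
\end{theorem}

The proof uses the principle of \cite{HKLR} that a hyperk\"ahler metric is recorded by its real twistor lines. Algebraic twistor spaces of cones also appear in the work of Bielawski and Foscolo \cite{BF}. On a cone, the twistor lines correspond to the orbits of the Euler vector field $E$ and its rotations $IE$, $JE$, $KE$. The orbit through $x\in U$ is the germ of a holomorphic map $\varphi_x$ from $\C^2$ to $X$.

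When the singular locus is not isolated, it is not clear that these germs can be continued. We prove that $\varphi_x$ is polynomial by a Liouville argument along the orbits. This adapts the cutoff method which Odaka used for his Bochner principle \cite[\S\,2]{Odaka}. We then show that $\tau(x)=\varphi_x(0,1)$ is an antiholomorphic polynomial map, and that $\varphi_x$ is isolated among the homogeneous polynomial maps $\varphi:\C^2\to X$ satisfying
\[
\varphi(1,0)=x,\qquad \varphi(0,1)=\tau(x).
\]
Since $\varphi_x$ pulls the symplectic form back to $r(x)^2\,du\wedge dv$, the Monge--Amp\`ere equation is replaced by finitely many polynomial equations.

Along the way we find that the weights of $X$ are integers and that the group $\HH^\times$ of nonzero quaternions acts on $U$. We claim no novelty for these two facts. They were conjectured in \cite[Conj.~4.11]{NO} and proved there under additional hypotheses, and quasi-regularity is proved in general in \cite{Odaka}.

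A bounded plurisubharmonic function which is semialgebraic is automatically continuous. This leads to our second result (see Theorems \ref{thm:cont} and \ref{thm:completion} and Corollary \ref{cor:action}).

\begin{theorem}\label{thm:main2}
Let $X\subset\C^N$ be an affine hyperk\"ahler cone.
\begin{enumerate}
\item The potential $r^2$ extends to a semialgebraic, locally H\"older continuous function on $X$.
\item The metric completion of $U$ is $X$. On compact subsets, its distance is bi-H\"older equivalent to the Euclidean distance.
\item The action of $\HH^\times$ extends to a continuous semialgebraic action on $X$.
\end{enumerate}
\end{theorem}

Part (3) yields a homeomorphism of Kostant--Sekiguchi type which includes the singular points (Corollary \ref{cor:KS}). Our arguments need the hyperk\"ahler structure, and we prove nothing about other Calabi--Yau cones.

\subsection{Outline}

Affine hyperk\"ahler cones and their quaternionic vector fields are introduced in \S\,\ref{sec:prelim}. In \S\,\ref{sec:planes} we state that the maps $\varphi_x$ are polynomial and draw the geometric consequences. The proof of that statement is given in \S\,\ref{sec:analysis}, once the necessary cutoff functions have been constructed. Theorem \ref{thm:main1} is proved in \S\,\ref{sec:alg} and Theorem \ref{thm:main2} in \S\,\ref{sec:sing}.

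\begin{notation}
We identify $\C$ with $\R+\R\qi\subset\HH$, and $\HH$ with $\C^2$ by $q=u+v\qj$. Thus the complex structure of $\HH$ is left multiplication by $\qi$, and right multiplications are complex linear. The Laplacian $\Delta$ is the trace of the Hessian. We abbreviate plurisubharmonic to psh. The letter $C$ denotes a positive constant which may change from line to line. Our reference for semialgebraic geometry is \cite{BCR}.
\end{notation}

\section{Preliminaries on hyperk\"ahler cones}\label{sec:prelim}

\subsection{Affine hyperk\"ahler cones}\label{subsec:cones}

Let $X$ be an irreducible normal affine variety of dimension $2n\geq2$, with a grading
\[
\C[X]=\bigoplus_{d\in\R_{\geq0}}\C[X]_d,\qquad \C[X]_0=\C .
\]
Choose nonzero homogeneous generators $z_1,\dots,z_N$ of weights $d_1,\dots,d_N>0$. They embed $X$ in $\C^N$, and we call the origin $o$ the vertex. Put $U=X^{reg}\setminus\{o\}$ and $\Sigma=X\setminus U$. Then $U$ is connected and $\dim\Sigma\leq 2n-2$. Let $E$ be the real vector field generating the dilations $z_a\mapsto e^{d_as}z_a$, $s\in\R$.

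\begin{definition}\label{defn:cone}
We call $X$ an \emph{affine hyperk\"ahler cone} if $U$ carries a hyperk\"ahler structure $(g,I,J,K)$, where $I$ is the given complex structure, such that $\nabla E=\Id$ and the function $r=|E|_g$ satisfies the following for some $C$:
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} $C^{-1}\sum_a|z_a|^{1/d_a}\leq r\leq C\sum_a|z_a|^{1/d_a}$ on $U$;
\item\label{C2} on the annulus $\A=\{x\in U \mid 1\leq r(x)\leq2\}$ we have $|dz_a|_g\leq C\dist(\cdot,\Sigma)^{-C}$ for all $a$, where $\dist$ is the Euclidean distance.
\end{enumerate}
\end{definition}

\begin{theorem}[Odaka]\label{thm:odaka}
The analytic germ of any symplectic singularity is isomorphic to the germ of an affine hyperk\"ahler cone at its vertex.
\end{theorem}

The cone and its hyperk\"ahler structure are given by \cite[Cor.~1.3]{Odaka}, and \ref{C1} is \cite[Lemma~2.1]{Odaka}. Condition \ref{C2} is the polynomial metric estimate of \cite[\S\,2.3]{Odaka}. Indeed, over an annulus, that estimate bounds $g$ from below on a log resolution by a smooth metric times a power of the norm of the equation of the exceptional divisor. Theorem \ref{thm:odaka} serves only to supply examples: all our proofs start from Definition \ref{defn:cone}.

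\begin{example}\label{ex:sasaki}
The cone over a compact connected $3$-Sasakian manifold, with its vertex added, is the normal affine cone over a polarized projective orbifold, the twistor space (see \cite{BG}). Here $\Sigma=\{o\}$, so \ref{C1} and \ref{C2} follow from compactness.
\end{example}

From now on $X$ is an affine hyperk\"ahler cone. The quaternions act on $TU$ by $\qi\mapsto I$, $\qj\mapsto J$, $\qk\mapsto K$. For imaginary $p$ we put $\omega_p=g(p\,\cdot,\cdot)$, so that $\sigma=\omega_\qj+i\omega_\qk$ is a holomorphic symplectic form of weight $2$. Since $g$ is K\"ahler and Ricci-flat, all these tensors are real analytic.

The equation $\nabla E=\Id$ gives $\operatorname{grad}r^2=2E$ and $\Hess r^2=2g$. Hence $|dr|_g=1$, and $r^2$ is strictly psh for each of the parallel complex structures. We normalize $d^c$ so that $dd^cr^2=\omega_\qi$.

As $X$ is normal, $r^2$ extends to a psh function on $X$, whose value at a point of $\Sigma$ is the upper limit of its values on $U$ (\cite{GR}). The extension, still denoted by $r^2$, is locally the restriction of a psh function on an open subset of $\C^N$ (\cite{FN}). In particular, its pullback under any holomorphic map is psh. By \ref{C1} it is locally bounded and vanishes at $o$.

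\subsection{The quaternionic vector fields}\label{subsec:fields}

For $p,p'\in\HH$ we have $\nabla(pE)=p$, and therefore
\begin{equation}\label{eq:bracket}
[pE,p'E]=(p'p-pp')E .
\end{equation}
These vector fields thus integrate to a local left action $(q,x)\mapsto m_q(x)$ of $\HH^\times$ on $U$. The fields $IE$, $JE$, $KE$ are Killing and annihilate $r$.

For $x\in U$ and $q$ near $1$, set $\varphi_x(q)=m_q(x)$. The differential of $\varphi_x$ at $q$ sends $pq$ to $pE$. It commutes with left multiplication by $\qi$, so $\varphi_x$ is a germ of a holomorphic map $(\C^2,(1,0))\to(U,x)$. For $q,q'$ near $1$ we have
\begin{equation}\label{eq:group}
r(\varphi_x(q))=|q|\,r(x),\qquad \varphi_{\varphi_x(q)}(q')=\varphi_x(q'q).
\end{equation}

\begin{lemma}\label{lemma:dm}
Let $q=\exp p$ with $p$ small, and let $P_q$ be parallel transport along the path $t\mapsto m_{\exp tp}(x)$, $0\leq t\leq1$. Then $dm_q(V)=P_q(qV)$ for all $V\in T_xU$. Consequently
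\begin{equation}\label{eq:pull}
m_q^*g=|q|^2g,\qquad m_q^*\omega_{p'}=|q|^2\omega_{q^{-1}p'q}.
\end{equation}
\end{lemma}

\begin{proof}
The vector field $V(t)=dm_{\exp tp}(V)$ along the path has covariant derivative $\nabla_{V(t)}(pE)=pV(t)$, and the action of $p$ is parallel.
\end{proof}

We shall use the complex vector fields
\[
D=\tfrac12(JE-iKE),\qquad \overline D=\tfrac12(JE+iKE),\qquad H=-i\,IE .
\]
The first is of type $(1,0)$, and \eqref{eq:bracket} gives $[H,D]=-2D$ and $[\overline D,D]=-H$. If $f\in\C[X]_d$, then $\overline Df=0$ and $Hf=d\cdot f$. By induction,
\begin{equation}\label{eq:sl2}
\overline D D^{j+1}f=-(j+1)(d-j)\,D^jf,\qquad j\geq0 .
\end{equation}
Since $\qj(u+v\qj)=-\bar v+\bar u\qj$, the field $D$ corresponds under $\varphi_x$ to $-\bar v\,\partial_u+\bar u\,\partial_v$. The latter annihilates $\bar u$ and $\bar v$. Hence the holomorphic function $F_x=f\circ\varphi_x$ satisfies
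\begin{equation}\label{eq:taylor}
(u\partial_u+v\partial_v)F_x=d\cdot F_x,\qquad \partial_v^jF_x(1,0)=D^jf(x).
\end{equation}

Finally, let $\Box=(IE)^2+(JE)^2+(KE)^2$. Let $\Delta_S$ be the Laplacian of the link $\{r=1\}$, extended to $U$ so as to commute with dilations. Both operators are tangent to the level sets of $r$ and are formally self-adjoint. They satisfy
\begin{equation}\label{eq:polar}
r^2\Delta=E^2+(4n-2)E+\Delta_S,\qquad r^2\tr_{\HH E}\Hess=E^2+2E+\Box,
\end{equation}
where $\tr_{\HH E}$ is the trace over the four-dimensional subspace $\HH E\subset TU$.

\section{Twistor planes}\label{sec:planes}

\subsection{Polynomiality}

The following theorem is the analytic input for this section. Its proof is deferred to \S\,\ref{subsec:poly_proof}.

\begin{theorem}\label{thm:poly}
Let $0\neq f\in\C[X]_d$. Then $d$ is an integer, and for every $x\in U$ the function $F_x=f\circ\varphi_x$ is the homogeneous polynomial
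\begin{equation}\label{eq:Fx}
F_x(u,v)=\sum_{j=0}^{d}\frac{D^jf(x)}{j!}\,u^{d-j}v^j .
\end{equation}
\end{theorem}

Thus $\varphi_x$ extends to a $\C^\times$-equivariant morphism $\varphi_x:\C^2\to X$, which we call the \emph{twistor plane} through $x$. Its coefficients are real analytic in $x$. We can now define $m_q:U\to X$ for every $q\in\HH$ by $m_q(x)=\varphi_x(q)$.

\begin{lemma}\label{lemma:regular}
A holomorphic function $f$ on $U$ which is an eigenvector of $E$ is regular on $X$. In particular, $\sigma$ is an algebraic form.
\end{lemma}

\begin{proof}
By normality $f$ extends holomorphically to $X$, and near $o$ it is the restriction of a convergent power series on $\C^N$. The weights are integers, so $f$ transforms by a character of the circle group. Averaging the power series against that character gives a weighted homogeneous polynomial. It agrees with $f$ near $o$, and hence everywhere. Applying this to the Poisson brackets $\{z_a,z_b\}$ proves the last assertion.
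\end{proof}

\subsection{The real structure}

\begin{proposition}\label{prop:holo}
\begin{enumerate}
\item The map $\tau=m_\qj$ is given by polynomials in $\bar z_1,\dots,\bar z_N$.
\item If $q=u+v\qj$ with $u\neq0$, then $m_q:U\to X$ is holomorphic when $U$ is given the complex structure $q^{-1}\qi q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $f\in\C[X]_d$ and $x\in U$. Write $\partial F$ and $\bar\partial F$ for the $(1,0)$- and $(0,1)$-parts, with respect to $I$, of the differential at $x$ of the function $f\circ m_q$. By \eqref{eq:Fx}, both depend polynomially on $(u,v)$.

For $q$ near $1$ the form $\alpha=df\circ P_q$ is complex linear, and Lemma \ref{lemma:dm} gives
\[
d(f\circ m_q)(V)=\alpha(qV)=u\,\alpha(V)+v\,\alpha(JV).
\]
The first term is complex linear in $V$ and the second is antilinear. Therefore
\begin{equation}\label{eq:CR}
u\,\bar\partial F(V)=v\,\partial F(JV).
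\end{equation}
Being a polynomial identity, this holds for all $(u,v)$.

At $(u,v)=(0,1)$ it says that $f\circ\tau$ is antiholomorphic. Since $f\circ\tau=D^df/d!$ is an eigenvector of $E$, Lemma \ref{lemma:regular} applied to its conjugate proves (1). If $u\neq0$, then \eqref{eq:CR} gives $d(f\circ m_q)(V)=u^{-1}\partial F(qV)$. This is complex linear in $V$ for the complex structure $q^{-1}\qi q$, which proves (2).
\end{proof}

\subsection{Twistor planes and the singular locus}

\begin{proposition}\label{prop:avoid}
For every $x\in U$ we have $\varphi_x(\C^2\setminus\{0\})\subset U$. The maps $m_q$ define an action of $\HH^\times$ on $U$, and \eqref{eq:pull} holds for all $q\in\HH^\times$.
\end{proposition}

\begin{proof}
The set $\varphi_x^{-1}(U)$ is a nonempty Zariski open subset of $\C^2$, so it is connected. By real analytic continuation, \eqref{eq:group} holds for all $q\in\varphi_x^{-1}(U)$ and all $q'\in\HH$.

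Fix $x_0\in U$, and let $q=u+v\qj$ satisfy $u\neq0$ and $\varphi_{x_0}(q)\in U$. Such $q$ form a neighborhood of $1$. We claim that $m_q(U)\subset U$.

Give the source $U$ the complex structure $q^{-1}\qi q$, so that $m_q$ is holomorphic. Then $m_q^{-1}(U)$ is the complement of a proper analytic subset. On $m_q^{-1}(U)$, equation \eqref{eq:group} shows that $m_{q^{-1}}\circ m_q=\Id$ and $r^2\circ m_q=|q|^2r^2$. Both sides of the last equality are psh functions on all of $U$, and they agree almost everywhere. Hence they agree everywhere.

It follows that the strictly psh function $r^2$ is constant on the fibers of $m_q$. The fibers are therefore discrete. Since $X$ is normal and has the same dimension as $U$, the map $m_q$ is locally a finite branched covering of an open subset of $X$. Its degree is one, because it is injective on a dense open set. By normality it is a local biholomorphism, so $m_q(U)\subset X^{reg}$. The image misses $o$ because $r^2\circ m_q>0$. This proves the claim.

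A neighborhood of $1$ generates $\HH^\times$. The proposition now follows from \eqref{eq:group} and Lemma \ref{lemma:dm}.
\end{proof}

\section{Pluripotential theory and integration by parts}\label{sec:analysis}

This section uses only the material of \S\,\ref{sec:prelim}. All integrals are taken with respect to the Riemannian volume of $g$.

\subsection{Cutoff functions}

Let $h_1,\dots,h_m$ be homogeneous generators of the ideal of $\Sigma$, and put
\[
\psi=\log\sum_b|h_b|^2,\qquad \A_t=\A\cap\{\psi\geq-t\}.
\]
The function $\psi$ is psh on $X$ and smooth on $U$. The functions $E\psi$ and $E^2\psi$ are bounded. By \ref{C1}, the closure $\overline\A$ of $\A$ in $X$ is compact, and each $\A_t$ is a compact subset of $U$.

Fix a smooth function $\eta:\R\to[0,1]$ equal to $0$ on $(-\infty,-3]$ and to $1$ on $[-2,\infty)$. Set $\chi_t=\eta(\psi/t)$ for $t\geq1$.

The next lemma is a variant of the cutoff estimates in \cite[\S\,2]{Odaka}. We give a proof because we also need the operator $\Box$.

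\begin{lemma}\label{lemma:cutoff}
The annulus $\A$ has finite volume. If $L$ is either $\Box$ or $\Delta_S$, then
\begin{enumerate}
\item $|d\chi_t|_g+|L\chi_t|\leq e^{Ct}$ on $\A$;
\item $t\int_\A|L\chi_t|\to0$ as $t\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a real function $G$ on $U$, let
\[
\Lev G(V)=\tfrac12\big(\Hess G(V,V)+\Hess G(IV,IV)\big)
\]
be its Levi form, which does not depend on the K\"ahler metric. The Hessian and the Levi form have the same trace over any $I$-invariant subspace, such as $\HH E$. So \eqref{eq:polar} expresses $L\chi_t$ in terms of $\Lev\chi_t$, $E\chi_t$ and $E^2\chi_t$.

On $\A_{3t}$ the Euclidean derivatives of $\psi$ of order at most two are bounded by $e^{Ct}$. So are the norms $|dz_a|_g$, by \ref{C2}. This proves (1).

Choose a smooth convex function $\gamma$ which is constant on $(-\infty,-4]$, equals the identity on $[-1,\infty)$, and has $\gamma''>0$ in between. The functions $\psi_t=t\gamma(\psi/t)$ are smooth and psh, and they decrease to $\psi$. Since $|\eta'|\leq C\gamma'$ and $|\eta''|\leq C\gamma''$, we have $\pm\,t\Lev\chi_t\leq C\Lev\psi_t$. Hence
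\begin{equation}\label{eq:cut}
t\int_\A|L\chi_t|\leq C\int_{\A\cap\{\psi\leq-t\}}(\Delta\psi_t+1).
\end{equation}

Take a resolution $\pi:\wt X\to X$ which is an isomorphism over $U$ and on which the $h_b$ generate the ideal of a divisor $Z$. Then $\rho=r^2\circ\pi$ is a locally bounded psh function. Moreover $dd^c(\psi\circ\pi)=c[Z]+\Theta$, where $c>0$ and $\Theta$ is a smooth closed semipositive form.

We use the following standard facts (\cite{BT}, \cite[Ch.~III, \S\S\,3--4]{Demailly}). Monge--Amp\`ere products of psh functions are defined when all the factors are locally bounded, except possibly one with logarithmic poles along a divisor. They are symmetric in the factors, have locally finite mass, and are continuous along decreasing sequences. When all the factors are locally bounded, they put no mass on proper analytic subsets.

In particular $(dd^c\rho)^{2n}$ has locally finite mass, so $\A$ has finite volume. Also, the measures
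\[
\mu_t=dd^c(\psi_t\circ\pi)\wedge(dd^c\rho)^{2n-1}
\]
converge weakly to
\[
\mu=c\,(dd^c\rho)^{2n-1}\wedge[Z]+(dd^c\rho)^{2n-1}\wedge\Theta .
\]
The second summand puts no mass on $Z$. The first summand vanishes. Indeed, $r^2$ is locally a decreasing limit of smooth psh functions $\rho_\nu$ on open subsets of $\C^N$, and $\pi^*(dd^c\rho_\nu)^{2n-1}$ restricts to zero on $Z$ because $\dim\pi(Z)\leq2n-2$. Thus $\mu(Z)=0$.

The sets $B_s=\pi^{-1}(\overline\A\cap\{\psi\leq-s\})$ are compact and decrease to a subset of $Z$. For each $s$,
\[
\limsup_{t\to\infty}\mu_t(B_t)\leq\limsup_{t\to\infty}\mu_t(B_s)\leq\mu(B_s),
\]
and $\mu(B_s)\to0$ as $s\to\infty$. On $U$, the measure $\mu_t$ is a fixed multiple of $\Delta\psi_t$ times the volume. So the right side of \eqref{eq:cut} tends to zero.
\end{proof}

\subsection{A Liouville theorem}

\begin{proposition}\label{prop:liouville}
Let $L$ be either $\Box$ or $\Delta_S$. Let $G\geq0$ be a smooth function on $U$ such that $LG\geq0$ on $\A$ and $\int_{\A_t}e^G\leq e^{Ct}$ for all $t\geq1$. Then $LG=0$ on $\A$.
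\end{proposition}

\begin{proof}
Let $b>0$. On the set where $G>bt$ we have $G\leq2e^{G/2}\leq2e^{-bt/2}e^G$. Integrating by parts along the level sets of $r$, we get
\[
\int_\A\chi_t\,LG=\int_\A G\,L\chi_t\leq bt\int_\A|L\chi_t|+2e^{-bt/2}\sup_\A|L\chi_t|\int_{\A_{3t}}e^G .
\]
If $b$ is large enough, both terms tend to zero by Lemma \ref{lemma:cutoff}. Fatou's lemma gives $\int_\A LG=0$.
\end{proof}

\subsection{Polynomiality: proof of Theorem \ref{thm:poly}}\label{subsec:poly_proof}

Fix $0\neq f\in\C[X]_d$. We first control the derivatives of $f$ along the orbits.

\begin{lemma}\label{lemma:tempered}
For every $j\geq0$ there is a constant $C$ such that $\int_{\A_t}|D^jf|^2\leq e^{Ct}$ for all $t\geq1$.
\end{lemma}

\begin{proof}
For $j=0$ this holds because $f$ is bounded on $\A$. Put $w=D^jf$. By \eqref{eq:sl2} we have $\overline DDw=-cw$ for a real constant $c$. The vector field $D$ is divergence free and tangent to the level sets of $r$, so
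\[
\int_\A\chi_t^2|Dw|^2=c\int_\A\chi_t^2|w|^2-2\int_\A\chi_t\,(D\chi_t)\,w\,\overline{Dw}.
\]
By the Cauchy--Schwarz inequality,
\[
\int_{\A_t}|Dw|^2\leq\int_\A\chi_t^2|Dw|^2\leq\Big(2|c|+4\sup_\A|D\chi_t|^2\Big)\int_{\A_{3t}}|w|^2 .
\]
The lemma follows from Lemma \ref{lemma:cutoff}(1) by induction on $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Fix an integer $l>d$. For a holomorphic function $F$ of $(u,v)$, put
\[
\|F^{(l)}\|^2=\sum_{j=0}^l\binom lj\,|\partial_u^{l-j}\partial_v^jF|^2 .
\]
This is the squared norm of the tensor of $l$-th derivatives, so it is invariant under unitary changes of coordinates. Define
\[
Q(x)=r(x)^{-2d}\,\|F_x^{(l)}\|^2(1,0).
\]
By \eqref{eq:taylor}, $\partial_u^{l-j}\partial_v^jF_x(1,0)$ is a constant multiple of $D^jf(x)$. Hence $Q$ is smooth and dilation invariant, and $\int_{\A_t}Q\leq e^{Ct}$ by Lemma \ref{lemma:tempered}.

Right multiplication by $q$ is $|q|$ times a unitary transformation of $\C^2$. So \eqref{eq:group} gives, for $q$ near $1$,
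\begin{equation}\label{eq:Q}
Q(\varphi_x(q))=r(x)^{-2d}\,|q|^{2(l-d)}\,\|F_x^{(l)}\|^2(q).
\end{equation}
On dilation invariant functions, $\Box$ corresponds under $\varphi_x$ to $|q|^2\Delta_0$, where $\Delta_0$ is the flat Laplacian of $\HH$. The function $\log\|F_x^{(l)}\|^2$ is psh, and $|q|^2\Delta_0\log|q|^2=4$. Therefore $\Box\log Q\geq4(l-d)$ wherever $Q>0$.

Put $G=\log(1+Q)$. This is a convex increasing function of $\log Q$, so
\[
\Box G\geq4(l-d)\,\frac{Q}{1+Q}
\]
wherever $Q>0$. The inequality also holds at the zeros of $Q$, since these are minima of $G$. Proposition \ref{prop:liouville} now shows that $Q=0$ on $\A$, and hence on $U$.

By \eqref{eq:Q}, all $l$-th derivatives of $F_x$ vanish, so $F_x$ is a polynomial. It is homogeneous of degree $d$, and it is nonzero whenever $f(x)\neq0$. Thus $d$ is an integer, and \eqref{eq:Fx} follows from \eqref{eq:taylor}.
\end{proof}

\section{Algebraicity of the metric}\label{sec:alg}

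\subsection{The variety of homogeneous planes}

Let $Y$ be the set of $\C^\times$-equivariant morphisms $\varphi:\C^2\to X$. It is the closed algebraic subset of $\bigoplus_a\C[u,v]_{d_a}$ consisting of the tuples of binary forms which satisfy the equations of $X$. Consider the morphism
\[
\operatorname{ev}:Y\to X\times X,\qquad \varphi\mapsto\big(\varphi(1,0),\varphi(0,1)\big).
\]

\begin{proposition}\label{prop:isolated}
For every $x\in U$, the differential of $\operatorname{ev}$ is injective on the Zariski tangent space of $Y$ at $\varphi_x$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:avoid}, the bundle $\varphi_x^*TU$ is defined on $\C^2\setminus\{0\}$. Since $\nabla(pE)=p$ is parallel, the curvature tensor satisfies $R(\cdot,\cdot)pE=0$. By the symmetries of $R$ we get $R(pE,p'E)=0$. So the Levi-Civita connection on $\varphi_x^*TU$ is flat. As $\C^2\setminus\{0\}$ is simply connected, parallel transport gives a holomorphic trivialization with fiber $T_xU$.

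A tangent vector to $Y$ at $\varphi_x$ is a tuple of binary forms of degrees $d_a$ whose value at each $q\neq0$ is tangent to $X$ at $\varphi_x(q)$. It is thus a holomorphic section $V$ of $\varphi_x^*TU$ satisfying $V(tq)=dm_t(V(q))$ for $t>0$. By Lemma \ref{lemma:dm}, in the parallel trivialization this reads $V(tq)=tV(q)$. By Hartogs' theorem $V$ extends to $\C^2$, and so it is a linear map $\C^2\to T_xU$. If it vanishes at $(1,0)$ and at $(0,1)$, it is zero.
\end{proof}

\subsection{The potential as an algebraic function}

\begin{theorem}\label{thm:nash}
The map $U\to Y$, $x\mapsto\varphi_x$, is a Nash map. The function $r^2$, the tensors $g,I,J,K$ and the action of $\HH^\times$ on $U$ are Nash.
\end{theorem}

\begin{proof}
Let $Y^\circ\subset Y$ be the Zariski open set on which $\operatorname{ev}$ has injective differential. The restriction of $\operatorname{ev}$ to $Y^\circ$ has finite fibers. Put
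\[
\Gamma=\{(x,\varphi)\in U\times Y^\circ\mid\operatorname{ev}(\varphi)=(x,\tau(x))\}.
\]
By Proposition \ref{prop:holo}(1), $\Gamma$ is semialgebraic. Its projection to $U$ has finite fibers. By Proposition \ref{prop:isolated}, $x\mapsto(x,\varphi_x)$ is a continuous section of this projection.

By cylindrical decomposition (\cite[\S\,2.3]{BCR}), $U$ is a finite union of connected semialgebraic sets, over each of which $\Gamma$ is a finite disjoint union of graphs of continuous semialgebraic maps. Over each such set a continuous section coincides with one of the graphs. Hence $x\mapsto\varphi_x$ is semialgebraic. It is smooth, so it is Nash.

It follows that the action $(q,x)\mapsto\varphi_x(q)$ and the vector field $JE$ are Nash. Now
\[
\sigma(E,JE)=g(JE,JE)+i\,g(KE,JE)=r^2,
\]
and $\sigma$ is algebraic by Lemma \ref{lemma:regular}. So $r^2$ is Nash. Derivatives of Nash functions are Nash, so $\omega_\qi=dd^cr^2$ and $g$ are Nash. Finally, $J$ and $K$ are obtained from $g$ and $\sigma$ by linear algebra.
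\end{proof}

Together with Theorem \ref{thm:odaka}, this proves Theorem \ref{thm:main1}. Example \ref{ex:sasaki} gives the following special case.

\begin{corollary}
Every compact $3$-Sasakian manifold is isometric to a compact Nash manifold equipped with a Nash Riemannian metric.
\end{corollary}

\begin{example}
Suppose that $\C[X]$ is generated in weight $2$. Then $\varphi_x(u,v)=u^2x+uv\,y+v^2\tau(x)$, where $y\in T_xU$ is the value of $JE$ at $x$. The vector $y$ is an isolated solution of the equations expressing that this conic lies in $X$. The potential is $r(x)^2=\sigma_x(2x,y)$.
\end{example}

\begin{remark}
Suppose that the equations of $X$, the form $\sigma$ and the map $\tau$ have algebraic numbers as coefficients. If $x\in U$ has algebraic coordinates, then $\varphi_x$ is an isolated solution of a system defined over $\overline{\mathbb Q}$. So $r(x)^2$ is an algebraic number.
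\end{remark}

\section{The metric near the singular locus}\label{sec:sing}

\subsection{Continuity of the potential}

\begin{theorem}\label{thm:cont}
The psh function $r^2$ on $X$ is continuous, semialgebraic and locally H\"older continuous.
\end{theorem}

\begin{proof}
Let $y\in\Sigma$. Suppose that $r^2(x_\nu)\to c$ for a sequence $x_\nu\in U$ converging to $y$. Then $(y,c)$ lies in the closure of the graph of $r^2|_U$, which is semialgebraic by Theorem \ref{thm:nash}. The Nash curve selection lemma (\cite[Prop.~8.1.13]{BCR}) provides a real analytic arc $\beta:(-\epsilon,\epsilon)\to\C^N$ such that $\beta(0)=y$, $\beta(t)\in U$ for $t>0$, and $r^2(\beta(t))\to c$ as $t\downarrow0$.

The arc extends to a holomorphic map from a small disc. This map takes values in $X$, because the equations of $X$ hold along a real interval. So $r^2\circ\beta$ is subharmonic on the disc. A segment is not thin at its endpoint (\cite[Thm.~3.8.3]{Ransford}), which means that
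\[
r^2(y)=\limsup_{t\downarrow0}r^2(\beta(t))=c .
\]

Since $r^2$ is locally bounded, we conclude that $r^2(x)\to r^2(y)$ as $x\to y$ in $U$. As $U$ is dense, $r^2$ is continuous on $X$. Its graph is the closure of a semialgebraic set, so it is semialgebraic. A continuous semialgebraic function is H\"older continuous on compact semialgebraic sets, by the \L ojasiewicz inequality (\cite[Cor.~2.6.7]{BCR}).
\end{proof}

\subsection{The metric completion}

Let $\delta$ be the Riemannian distance of $(U,g)$. We first improve \ref{C2} by a Schwarz lemma argument of Chern--Lu type.

\begin{lemma}\label{lemma:lip}
We have $|dz_a|_g\leq C\,r^{d_a-1}$ on $U$ for all $a$.
\end{lemma}

\begin{proof}
Consider the smooth dilation invariant functions
\[
P=\sum_ar^{2-2d_a}|dz_a|^2_g>0,\qquad M=\sum_ar^{-2d_a}|z_a|^2 .
\]
The function $M$ is bounded by \ref{C1}, and we must show that $P$ is bounded.

Since $g$ is Ricci-flat and $dz_a$ is holomorphic, Bochner's formula gives $\Delta\log|dz_a|_g^2\geq0$ where $dz_a\neq0$. By \eqref{eq:polar}, the logarithm of each summand of $P$ has $\Delta_S$-Laplacian at least $-C$ there. By convexity of $(s_a)\mapsto\log\sum e^{s_a}$, we get $\Delta_S\log P\geq-C$ on a dense set, and hence everywhere. Similarly, $\Delta|z_a|^2=2|dz_a|^2_g$ gives $\Delta_SM\geq2P-C$. So $G_0=\log P+M$ satisfies
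\[
\Delta_SG_0\geq2P-C .
\]

Choose $b>0$ such that $\Delta_SG_0>0$ wherever $G_0\geq b$. Let $\kappa$ be a smooth convex function which vanishes on $(-\infty,b]$ and has $0<\kappa'\leq1$ on $(b,\infty)$. Then $G=\kappa(G_0)$ satisfies $\Delta_SG\geq0$, with strict inequality where $G_0>b$. Moreover $e^G\leq1+CP$, which is at most $e^{Ct}$ on $\A_t$ by \ref{C2}. Proposition \ref{prop:liouville} shows that $G_0\leq b$.
\end{proof}

In the next proof, the passage from a H\"older potential to a H\"older distance by Morrey's lemma follows Y.~Li \cite{Li}.

\begin{theorem}\label{thm:completion}
The distance $\delta$ extends to a complete metric on $X$. For every compact set $B\subset X$ there are $C,\epsilon>0$ such that
\[
C^{-1}|x-x'|\leq\delta(x,x')\leq C|x-x'|^\epsilon,\qquad x,x'\in B .
\]
In particular, $X$ is the metric completion of $U$.
\end{theorem}

\begin{proof}
The weights $d_a$ are positive integers. So by Lemma \ref{lemma:lip} the $|dz_a|_g$ are bounded wherever $r$ is bounded. Since $r$ is $1$-Lipschitz for $\delta$, this gives the first inequality for $x,x'\in B\cap U$.

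For the second inequality, let $\pi:\wt X\to X$ and $\rho=r^2\circ\pi$ be as in the proof of Lemma \ref{lemma:cutoff}, and identify $U$ with $\wt X\setminus Z$. We work in a small coordinate chart of $\wt X$, with flat gradient $\nabla_0$ and flat Laplacian $\Delta_0$. By Theorem \ref{thm:cont}, $\rho$ is H\"older there, with some exponent $\alpha\in(0,1]$. Testing the positive measure $\Delta_0\rho$ against a bump function shows that its mass on a ball of radius $s$ is at most $Cs^{4n-2+\alpha}$.

For $x_0\in U$, put $w=\min(\delta(x_0,\cdot),1)$. Off $Z$ this function is locally Lipschitz, and $|\nabla_0w|^2\leq C\Delta_0\rho$ almost everywhere. Since $w$ is bounded and $Z$ has real codimension two, $w$ belongs to $W^{1,2}$ across $Z$. Morrey's lemma (\cite[Thm.~7.19]{GT}) shows that $w$ is H\"older with exponent $\alpha/2$, with a constant independent of $x_0$. Hence $\delta$ extends to a locally H\"older continuous pseudometric on $\wt X$.

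We claim that this pseudometric vanishes on the fibers of $\pi$. Let $\beta$ be a small holomorphic disc in a fiber. In a chart, choose translates $\beta_\nu\to\beta$ which are not contained in $Z$. The functions $\rho\circ\beta_\nu$ converge uniformly to a constant, so the masses of their Laplacians on a smaller disc tend to zero. Up to a constant factor, these masses bound the Dirichlet energies of $w\circ\beta_\nu$. So the uniform limit $w\circ\beta$ is constant.

Thus $w$ is locally constant on the smooth part of each reduced fiber. By continuity it is constant on each irreducible component. The fibers are connected because $X$ is normal, so $w$ is constant on each fiber. Letting $x_0$ approach a point of the fiber proves the claim.

Therefore $\delta$ descends to $X$. On $\wt X\times\wt X$ it is locally H\"older and vanishes on the zero set of the real analytic function $(y,y')\mapsto|\pi(y)-\pi(y')|^2$. The \L ojasiewicz inequality for this function gives the second inequality. The first inequality extends to $B$ by continuity, so $\delta$ is a metric inducing the usual topology of $X$.

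Finally, $r$ is bounded along any Cauchy sequence, and the sublevel sets of $r$ are compact by \ref{C1}. So $\delta$ is complete.
\end{proof}

\begin{corollary}\label{cor:action}
The action of $\HH^\times$ on $U$ extends to a continuous semialgebraic action on $X$.
\end{corollary}

\begin{proof}
By \eqref{eq:pull}, $m_q$ multiplies distances by $|q|$, so it extends to the completion $X$. These maps are equicontinuous for $q$ in a compact set, and the action is continuous on the dense subset $U$. Hence the extended action is continuous. Its graph is the closure, in $\HH^\times\times X\times X$, of the graph of the action on $U$. That graph is semialgebraic by Theorem \ref{thm:nash}.
\end{proof}

This completes the proof of Theorem \ref{thm:main2}.

\subsection{A Kostant--Sekiguchi homeomorphism}

Vergne \cite{Vergne} realized the Kostant--Sekiguchi correspondence by hyperk\"ahler rotation, one orbit at a time. Chen and Nadler \cite{CN} used quiver varieties to obtain homeomorphisms of entire singular cones in the classical types. By Corollary \ref{cor:action}, the same rotation argument applies to every affine hyperk\"ahler cone.

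\begin{corollary}\label{cor:KS}
Let $\theta$ be a graded algebraic involution of $X$ with $r\circ\theta=r$ and $\theta^*\sigma=-\sigma$. Then $\iota=\tau\circ m_\qi^{-1}\circ\theta$ is an antiholomorphic algebraic involution with $\iota^*\sigma=\bar\sigma$. The real locus $X^\iota$ is semialgebraically homeomorphic to the complex subvariety $X^\theta$.
\end{corollary}

\begin{proof}
The involution $\theta$ preserves $g$, $E$ and $I$, and changes the signs of $J$ and $K$. Hence $\theta\circ m_q=m_{\qi q\qi^{-1}}\circ\theta$, and $\theta_0=m_\qi^{-1}\circ\theta$ commutes with $\HH^\times$. The map $m_\qi$ is the algebraic action of $i\in\C^\times$, so $\theta_0$ is algebraic and preserves $\sigma$. By Proposition \ref{prop:holo}(1) and \eqref{eq:pull}, $\iota=m_\qj\circ\theta_0$ is antiholomorphic and algebraic, and $\iota^*\sigma=\bar\sigma$.

The unit quaternion $a=(1+\qk)/\sqrt2$ satisfies $a\qi a^{-1}=\qj$. Therefore $\iota=m_a\circ\theta\circ m_a^{-1}$. So $\iota$ is an involution, and $m_a$ maps $X^\theta$ onto $X^\iota$.
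\end{proof}

\subsection{Speculations}

\begin{enumerate}[1.]
\item We have shown that $\HH^\times$ preserves the smooth locus and its complement. We expect that it preserves every symplectic leaf, and that $r^2$ restricts to a hyperk\"ahler potential on each leaf. We have not proved this.

\item The degree of the algebraic function $r^2$ is bounded by the number of isolated homogeneous planes through two general points of $X$. It would be interesting to compute this degree for nilpotent orbits and for Coulomb branches.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{Beauville}
A.~Beauville.
\newblock Symplectic singularities.
\newblock {\em Invent. Math.}, 139:541--549, 2000.

\bibitem{BT}
E.~Bedford and B.~A. Taylor.
\newblock A new capacity for plurisubharmonic functions.
\newblock {\em Acta Math.}, 149:1--40, 1982.

\bibitem{Bellamy}
G.~Bellamy.
\newblock Coulomb branches have symplectic singularities.
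\newblock {\em Lett. Math. Phys.}, 113, 2023.

\bibitem{BF}
R.~Bielawski and L.~Foscolo.
\newblock Deformations of hyperk\"ahler cones.
\newblock arXiv:2012.14895.

\bibitem{BCR}
J.~Bochnak, M.~Coste, and M.-F. Roy.
\newblock {\em Real algebraic geometry}.
\newblock Springer, Berlin, 1998.

\bibitem{BG}
C.~P. Boyer and K.~Galicki.
\newblock 3-Sasakian manifolds.
\newblock arXiv:hep-th/9810250.

\bibitem{CN}
T.-H. Chen and D.~Nadler.
\newblock Real and symmetric matrices.
\newblock {\em Duke Math. J.}, 172, 2023.

\bibitem{ChoChoi}
Y.-W.~L. Cho and Y.-J. Choi.
\newblock Continuity of singular K\"ahler--Einstein potentials on normal projective varieties.
\newblock Preprint.

\bibitem{Demailly}
J.-P. Demailly.
\newblock {\em Complex analytic and differential geometry}.
\newblock Online book, 2012.

\bibitem{DS}
S.~Donaldson and S.~Sun.
\newblock Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry, II.
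\newblock {\em J. Differential Geom.}, 107:327--371, 2017.

\bibitem{FN}
J.~E. Forn{\ae}ss and R.~Narasimhan.
\newblock The Levi problem on complex spaces with singularities.
\newblock {\em Math. Ann.}, 248:47--72, 1980.

\bibitem{GT}
D.~Gilbarg and N.~S. Trudinger.
\newblock {\em Elliptic partial differential equations of second order}.
\newblock Springer, Berlin, 2001.

\bibitem{GR}
H.~Grauert and R.~Remmert.
\newblock Plurisubharmonische Funktionen in komplexen R\"aumen.
\newblock {\em Math. Z.}, 65:175--194, 1956.

\bibitem{GGZ}
V.~Guedj, H.~Guenancia, and A.~Zeriahi.
\newblock Continuity of singular K\"ahler--Einstein potentials.
\newblock {\em Int. Math. Res. Not.}, 2023.

\bibitem{HKLR}
N.~J. Hitchin, A.~Karlhede, U.~Lindstr\"om, and M.~Ro\v{c}ek.
\newblock Hyperk\"ahler metrics and supersymmetry.
\newblock {\em Comm. Math. Phys.}, 108:535--589, 1987.

\bibitem{Kaledin}
D.~Kaledin.
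\newblock Symplectic singularities from the Poisson point of view.
\newblock {\em J. Reine Angew. Math.}, 600:135--156, 2006.

\bibitem{KS1}
P.~Kobak and A.~Swann.
\newblock HyperK\"ahler potentials in cohomogeneity two.
\newblock arXiv:math/0001024.

\bibitem{KS2}
P.~Kobak and A.~Swann.
\newblock HyperK\"ahler potentials via finite-dimensional quotients.
\newblock arXiv:math/0001027.

\bibitem{Kronheimer}
P.~B. Kronheimer.
\newblock Instantons and the geometry of the nilpotent variety.
\newblock {\em J. Differential Geom.}, 32:473--490, 1990.

\bibitem{Li}
Y.~Li.
\newblock On collapsing Calabi--Yau fibrations.
\newblock {\em J. Differential Geom.}, 117:451--483, 2021.

\bibitem{NO}
Y.~Namikawa and Y.~Odaka.
\newblock Canonical torus action on symplectic singularities.
\newblock arXiv:2503.15791.

\bibitem{Nghiem}
T.-T. Nghiem.
\newblock On the regularity of conical Calabi--Yau potentials.
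\newblock {\em Ann. Polon. Math.}, 131, 2023.

\bibitem{Odaka}
Y.~Odaka.
\newblock Symplectic singularity as hyperK\"ahler cone.
\newblock arXiv:2610.35510.

\bibitem{Ransford}
T.~Ransford.
\newblock {\em Potential theory in the complex plane}.
\newblock Cambridge University Press, 1995.

\bibitem{Swann}
A.~Swann.
\newblock HyperK\"ahler and quaternionic K\"ahler geometry.
\newblock {\em Math. Ann.}, 289:421--450, 1991.

\bibitem{Sz}
G.~Sz\'ekelyhidi.
\newblock Singular K\"ahler--Einstein metrics and RCD spaces.
\newblock Preprint, 2024.

\bibitem{Vergne}
M.~Vergne.
\newblock Instantons et correspondance de Kostant--Sekiguchi.
\newblock {\em C. R. Acad. Sci. Paris S\'er. I Math.}, 320:901--906, 1995.

\bibitem{Villumsen}
M.~Villumsen.
\newblock Cohomogeneity-three hyperK\"ahler metrics on nilpotent orbits.
\newblock arXiv:math/0406009.

\bibitem{XZ}
C.~Xu and Z.~Zhuang, with an appendix by H.~Guenancia.
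\newblock Stable degeneration, non-degenerate forms, and Kaledin's conjecture.
\newblock arXiv:2606.02401.

\end{thebibliography}

\end{document}
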